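\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hloc}{\mathbf{H}_{\mathrm{loc}}}
\newcommand{\Hglob}{\mathbf{H}_{\mathrm{glob}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\LG}{LG}

\newtheorem{theorem}{Theorem}[section]
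\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Mordell--Weil groups in cyclotomic $\Z_p$-extensions]
{Mordell--Weil groups in cyclotomic $\Z_p$-extensions of non-abelian number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10 (primary), 11R23, 11J81, 11G30 (secondary)}
\keywords{abelian variety, Mordell--Weil group, Iwasawa theory,
non-ordinary reduction, $p$-adic transcendence}

\begin{document}

\begin{abstract}
Let $A/\Q$ be a principally polarized abelian variety of dimension $g$ with good reduction
and maximal local monodromy at an odd prime $p$. We prove Mazur's finite generation conjecture
for $A$ over the cyclotomic $\Z_p$-extension of every number field of even degree $m$ with
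square-free discriminant, provided $g>(m-1)(m-2)$. Nothing is assumed about Selmer groups or
$L$-functions. We deduce the conjecture of Parshin and Zarhin over all these fields for a
positive proportion of the hyperelliptic curves of suitable large genus.
\end{abstract}

\maketitle

\section{Introduction}

The Mordell--Weil theorem fails over most infinite extensions of $\Q$. In 1972, Mazur
\cite{mazur} asked whether it survives in the cyclotomic $\Z_p$-extension of a number field,
and a positive answer has come to be known as his conjecture. Parshin and Zarhin \cite{zp}
made the companion conjecture that a curve of genus at least two has only finitely many points
over such a tower.

Two kinds of results are available. The first comes from modular forms: by Kato \cite{kato} and
Rohrlich \cite{rohrlich}, Mazur's conjecture holds for the abelian varieties attached to
newforms, over every \emph{abelian} number field. The second allows other number fields, but
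starts from information about a Selmer group over the field in question. Mazur's own theorem
for ordinary primes assumes that the Selmer group at the bottom of the tower is finite. At
supersingular primes, Lei and Ponsinet \cite{lp} assume that signed Selmer groups are
cotorsion. In this paper, we prove the conjecture for a class of abelian varieties over large
families of \emph{non-solvable} number fields, with no information of either kind. The
condition on the abelian variety is local at $p$, apart from a polarization, and one variety
serves all the fields of a given degree in these families.

To be specific, let $p$ be an odd prime, let $\Q_\infty=\bigcup_n\Q_n$ be the
$\Z_p$-extension of $\Q$, where $[\Q_n:\Q]=p^n$, and write $F_n=F\Q_n$ and
$F_\infty=F\Q_\infty$ for a number field $F$.

\begin{definition}
Let $A/\Q$ be a principally polarized abelian variety, and put $V=T_pA\otimes\Q_p$. We call $A$
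\emph{generic at $p$} if it has good reduction at $p$ and the image of
$\Gal(\overline{\Q}_p/\Q_p)$ is Zariski dense in $\GSp(V)$.
\end{definition}

We call $a\in\Q^\times$ a \emph{non-residue} if $ap^{-\ord_p(a)}$ is not a square modulo $p$.
Here is our main result.

\begin{maintheorem}\label{main}
Let $A/\Q$ be generic at $p$ and of dimension $g$. Let $F$ be a number field of degree $m\geq2$
whose Galois group is doubly transitive and whose ramification indices above $p$ divide $p-1$.
Suppose that
\begin{enumerate}
\item[(a)] $m$ is even and $g>(m-1)(m-2)$, or
\item[(b)] $m$ is odd, $(-1)^{(m-1)/2}\,m\disc(F)$ is a non-residue, and $2g>(m-1)(m-3)$.
\end{enumerate}
Then $A(F_\infty)$ is finitely generated.
\end{maintheorem}

A field with square-free discriminant satisfies the two standing conditions on $F$ for every
odd $p$. Indeed, its non-trivial inertia groups are generated by transpositions, and they
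generate the Galois group by Minkowski's theorem, so that this group is $S_m$. We also show that
there are many generic Jacobians. Together with Faltings' theorem, this gives:

\begin{corollary}\label{curves}
Let $p$ be an odd prime and $m_0$ an integer. For infinitely many $g$, a positive proportion of
the monic polynomials $f\in\Z[x]$ of degree $2g+1$, ordered by the largest absolute value of a
coefficient, define a curve $\mathcal C:y^2=f(x)$ with the following property. For every
number field $F$ of even degree at most $m_0$ with square-free discriminant,
$\mathrm{Jac}(\mathcal C)(F_\infty)$ is finitely generated and $\mathcal C(F_\infty)$ is finite.
\end{corollary}

To our knowledge, neither conjecture was known in such a case. We do not prove either of them
in general: we say nothing about ordinary primes, about degrees that are large compared to
$\sqrt g$, or about the fields of odd degree left out by (b).

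The usual way to bound the rank in a tower is to show that the global cohomology is transverse
to the local condition at $p$. We cannot show this, and we exploit its possible failure instead.
The local condition at level $n$ is given by a Lagrangian $\ell_n$, the kernel of a product of
$n$ matrices evaluated at a $p^n$-th root of unity. We prove that $\ell_n$ eventually avoids
any given proper subvariety of the Lagrangian Grassmannian over the Iwasawa algebra. An
intersection with the global cohomology must then persist when $\ell_n$ is moved. Differentiating,
we find that the $p$-adic logarithms of a new point are \emph{isotropic} for a trace form. Under
(a) or (b) this form is not split, so the logarithms span less than half of the available space.
A transcendence theorem of Waldschmidt says that they span almost half of it when $g$ is large.
The two bounds are incompatible, so there are no new points.

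\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{matrix} recalls Perrin-Riou's regulator and its factorization through a logarithmic
matrix. Section \ref{ideas} derives the Main Theorem from the Genericity Proposition
\ref{genericity}, which we prove in Section \ref{proofgen}. Section \ref{examples} constructs
generic Jacobians. The last section compares our argument with that of Lei and Ponsinet and
explains where it stops.

\section{The Logarithmic Matrix}\label{matrix}

We begin with notation. Let $\gamma$ be a topological generator of
$\Gamma=\Gal(\Q_\infty/\Q)$, put $\Gamma_n=\Gal(\Q_n/\Q)$, and identify
$\Lambda=\Z_p[[\Gamma]]$ with $\Z_p[[X]]$ via $\gamma=1+X$. Let $\HH\subset\Q_p[[X]]$ be the ring
of series that converge on the open unit disc, let $\iota$ be the involution
$\gamma\mapsto\gamma^{-1}$, and put $t=\log(1+X)$. Fix a compatible system of primitive $p^n$-th
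roots of unity $\zeta_{p^n}\in\C_p$, and put $\pi_n=\zeta_{p^n}-1$. For $n\geq1$, put
\[
\Phi_n=\sum_{i=0}^{p-1}\gamma^{ip^{n-1}},\qquad E_n=\Q_p[X]/(\Phi_n),\qquad e_n=1-\Phi_n/p .
\]
The field $E_n$ is quadratic over the fixed field $E_n^+$ of $\iota$. On a $\Q[\Gamma_n]$-module,
$e_n$ is the projector onto the kernel of the trace to level $n-1$.

Until the end of Section \ref{proofgen}, $A$ is generic at $p$ and of dimension $g$. Since
$\GSp(V)$ is connected, every open subgroup of $\Gal(\overline\Q_p/\Q_p)$ acts absolutely
irreducibly on $V$. Hence $\End(A_{\overline\Q})=\Z$, and the slopes of $\varphi$ on
$D=D_{\mathrm{cris}}(V)$ lie in $(-1,0)$. The polarization gives a symplectic form $[\,,\,]$ on
$D$, with $[\varphi a,\varphi b]=p^{-1}[a,b]$. The subspace $\Fil^0=\Fil^0D$ is Lagrangian, and
$D/\Fil^0=\Lie A\otimes\Q_p$. Choose a symplectic basis of the Fontaine--Laffaille lattice of
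$T_pA$ whose first $g$ vectors span $\Fil^0$. We use it to identify $D$ with $\Q_p^{2g}$, and we
write $J$ for its Gram matrix. The matrix of $\varphi$ then has the form
\[
C_\varphi=C\begin{pmatrix}I_g&0\\0&p^{-1}I_g\end{pmatrix}
\qquad\text{with } C\in\Sp_{2g}(\Z_p).
\]

\begin{definition}
Put
\[
C_n=\begin{pmatrix}I_g&0\\0&\Phi_nI_g\end{pmatrix}C^{-1},\qquad
M=\lim_{n\to\infty}C_\varphi^{\,n+1}C_n\cdots C_1\in M_{2g}(\HH),
\]
and let $\ell_n\subset\C_p^{2g}$ be the kernel of $(C_n\cdots C_1)(\pi_n)$.
\end{definition}

Such products were introduced for elliptic curves by Sprung \cite{sprung12}. This version and
its convergence are due to B\"uy\"ukboduk and Lei \cite[\S2]{bl}.

\begin{lemma}\label{adjoint}
The subspace $\ell_n$ is Lagrangian. Let $M^*=J^{-1}M^{\mathrm T}J$ be the adjoint of $M$. Then
$M^*M=MM^*=t/(pX)$, and $M^*(\pi_n)C_\varphi^{n+1}$ induces an isomorphism
$(D/\Fil^0)\otimes\C_p\to\ell_n$.
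\end{lemma}

\begin{proof}
The matrices $C_i$ and $C_\varphi$ are symplectic similitudes with multipliers $\Phi_i$ and
$1/p$, and $\prod_i(\Phi_i/p)=t/X$. This gives the formula for $M^*M$ and $MM^*$. At $\pi_n$,
the matrix $C_i$ is invertible for $i<n$ and equals $C_\varphi^{-1}$ for $i>n$, while $C_n$ has
image $\Fil^0\otimes\C_p$ and a Lagrangian kernel. So $M(\pi_n)$ has the Lagrangian kernel
$\ell_n$ and the Lagrangian image $C_\varphi^{n+1}\Fil^0\otimes\C_p$. Passing to the adjoint
exchanges the two.
\end{proof}

Now let $L$ be a number field containing $\mu_p$ whose completions above $p$ have the form
$L_w=K_w(\mu_p)$, with $K_w/\Q_p$ unramified. Then $\Gal(L_n/L)=\Gamma_n$, and every $w\mid p$
is totally ramified in $L_n$. The $E_n$-vector space $N_n=e_n(L_n\otimes\Q_p)$ carries the
non-degenerate Hermitian form
\begin{equation}\label{hermitian}
h(a,b)=\sum_{\tau\in\Gamma_n}\Tr_{L_n\otimes\Q_p/\Q_p}(a\cdot\tau b)\,\tau\ \in E_n .
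\end{equation}
Put $\Delta=\Gal(\Q_p(\mu_p)/\Q_p)=\F_p^\times$ and $R=\bigoplus_{w\mid p}K_w[\Delta]$. We give
$R$ the symmetric $\Q_p$-bilinear form in which different $w$ are orthogonal and
\[
(a\delta,a'\delta')=\begin{cases}\Tr_{K_w/\Q_p}(aa')&\text{if }\delta'=-\delta
\text{ in }\F_p^\times,\\0&\text{otherwise.}\end{cases}
\]
Let $\sigma$ be the Frobenius of $K_w$, and let $\Delta$ act on $\mu_{p^\infty}$ through the
Teichm\"uller character. The rule
$a\delta\mapsto\sigma^{-(n+1)}(a)\,\delta(\zeta_{p^{n+1}})$ defines an $E_n$-linear isomorphism
$j_n:R\otimes E_n\to N_n$. Computing traces of roots of unity gives
\begin{equation}\label{isometry}
h(j_nr,j_nr')=p^{n+1}(r,r'^{\,\iota}).
\end{equation}
We write $\{\,,\,\}$ for the bilinear form $[\,,\,]\otimes(\,,\,)$ on $D\otimes R$ and on its
scalar extensions.

Let $\Hloc=\Q_p\otimes\bigoplus_{w\mid p}\varprojlim_nH^1(L_{n,w},T_pA)$, and write $x_n$ for the
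image of $x\in\Hloc$ at level $n$. The local Tate pairings give a pairing
$\langle\,,\,\rangle:\Hloc\times\Hloc\to\Lambda[1/p]$, whose image at level $n$ is
$\sum_{\tau\in\Gamma_n}\langle x_n,\tau x'_n\rangle_{\mathrm{Tate}}\,\tau$.

\begin{theorem}[Perrin-Riou, Colmez, B\"uy\"ukboduk--Lei]\label{regulator}
There is a $\Lambda$-linear map $\LL:\Hloc\to D\otimes R\otimes\HH$ with these properties.
\begin{enumerate}
\item[(i)] For $n\geq1$, we have
$(\varphi^{-(n+1)}\otimes j_n)(\LL(x)\bmod\Phi_n)=p^{n+1}e_n\exp^*(x_n)$.
\item[(ii)] There is a $c\in\Q_p^\times$ such that
$\{\LL(x),\LL(x')^\iota\}=c\,t\,\langle x,x'\rangle$ for all $x,x'$.
\item[(iii)] We have $\LL=M\cdot\Col$ for a $\Lambda$-linear map
$\Col:\Hloc\to D\otimes R\otimes\Lambda[1/p]$.
\end{enumerate}
\end{theorem}

Here $\LL$ is the sum over $w$ of Perrin-Riou's regulators \cite{pr} for the representations
$\mathrm{Ind}_{K_w}^{\Q_p}V$. Part (i) is the interpolation formula and part (ii) is the explicit
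reciprocity law proved by Colmez \cite{colmez}; see \cite[Theorems II.6 and II.16]{berger} or
\cite[Appendix B]{lz}. The element $-1\in\Delta$ that occurs in the reciprocity law is built
into our form on $R$. Part (iii) is \cite[Theorem 1.1]{bl}: the induced representation has
Frobenius matrix $C_\varphi\otimes\sigma$, hence logarithmic matrix $M\otimes\sigma$.

Call $P\in A(L_n)\otimes\Q$ \emph{new} if $e_nP=P$. The logarithms of a new point at the places
above $p$ form an element $\log P\in(D/\Fil^0)\otimes N_n$. For
$\omega\in H^0(A,\Omega^1)$, viewed as a linear form on $D/\Fil^0$, we put
$\log_\omega P=\omega(\log P)\in N_n$.

\begin{lemma}\label{derivative}
For every large $n$ there is a $c_n\in\Q_p^\times$ with the following property. Let $x\in\Hloc$
be such that $e_nx_n$ is the Kummer class of a new point $P$. Then $\Phi_n$ divides $\LL(x)$, and
$\partial x:=\LL(x)/t\bmod\Phi_n$ satisfies
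\[
(\varphi^{-(n+1)}\otimes j_n)(\partial x)\equiv c_n\log P \pmod{\Fil^0\otimes N_n}.
\]
\end{lemma}

\begin{proof}
The divisibility follows from (i), since $\exp^*$ kills Kummer classes. As $\Phi_n$ divides $t$
exactly once, $\partial x\in D\otimes R\otimes E_n$ is defined. By (ii),
$\{\partial x,\LL(x')^\iota\}=c\langle x,x'\rangle$ in $E_n$ for all $x'\in\Hloc$. Put
$b=e_n\exp^*(x'_n)$. Up to factors in $\Q_p^\times$ depending only on $n$, the two sides equal
\[
([\,,\,]\otimes h)\big((\varphi^{-(n+1)}\otimes j_n)\partial x,\ b\big)
\qquad\text{and}\qquad([\,,\,]\otimes h)(\log P,\ b),
\]
the first by (i) and \eqref{isometry}, and the second by the definition of $\exp^*$. So it
suffices to see that $b$ runs through all of $\Fil^0\otimes N_n$. The map $\exp^*$ is surjective,
being dual to the injective map $\exp$. The cokernel of $x'\mapsto e_nx'_n$ embeds in
$\Q_p\otimes H^2_{\mathrm{Iw}}[\Phi_n]$. This vanishes for large $n$, because the second Iwasawa
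cohomology group $H^2_{\mathrm{Iw}}$ is finitely generated over $\Lambda$.
\end{proof}

\section{The Main Ideas}\label{ideas}

\subsection{Generic Lagrangians make the logarithms isotropic}

Let $\LG$ be the Grassmannian of Lagrangians for $J$, in its Pl\"ucker embedding. By a
\emph{form} we mean a homogeneous polynomial in the Pl\"ucker coordinates.

\begin{proposition}[Genericity Proposition]\label{genericity}
Let $\Psi(X;\,\cdot\,)$ be a form with coefficients in $\Lambda[1/p]$ that does not vanish
identically on $\LG$. Then $\Psi(\pi_n;\ell_n)\neq0$ for all large $n$.
\end{proposition}

The proof occupies Section \ref{proofgen}. To use the proposition, we need a variant of the
standard description of the tangent space to a determinantal variety.

\begin{lemma}\label{tangent}
Put $\VV=D\otimes\C_p$, and let $W\subset\VV\otimes R$ be a $\C_p$-subspace. Let
$\ell\subset\VV$ be a Lagrangian for which $\dim\big(W\cap(\ell\otimes R)\big)$ is as small as
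possible. Suppose that $w,w'\in\ell\otimes R$ satisfy $w\in W$ and $\{W,w'\}=0$. Then
$(\lambda w,\lambda w')=0$ for every linear form $\lambda$ on $\ell$.
\end{lemma}

\begin{proof}
Write $\lambda=[\,\cdot\,,v]$ with $v\in\VV$. For $s\in\C_p$, the transvection
$T_s(a)=a+s[a,v]v$ is symplectic. It induces a linear map
\[
\alpha+s\beta:\ \ell\otimes R\longrightarrow(\VV\otimes R)/W,
\]
whose kernel is isomorphic to $W\cap(T_s\ell\otimes R)$. So the rank of this map is largest at
$s=0$. We have $\alpha w=0$, and we claim that $\beta w\in\im\alpha$. If not, choose $u_i$ such
that the $\alpha u_i$ form a basis of $\im\alpha$. For all but finitely many $s$, the vectors
$(\alpha+s\beta)u_i$ and $(\alpha+s\beta)w=s\beta w$ are then independent, a contradiction.

The claim says that $v\otimes\lambda w\in W+\ell\otimes R$. This space is orthogonal to $w'$, and
so $0=\{v\otimes\lambda w,w'\}=-(\lambda w,\lambda w')$.
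\end{proof}

\begin{theorem}[Isotropy Theorem]\label{isotropy}
Let $L$ be as in Section \ref{matrix}. For all large $n$, every new point
$P\in A(L_n)\otimes\Q$ and every $\omega\in H^0(A,\Omega^1)$ satisfy
\[
h(\log_\omega P,\log_\omega P)=0 .
\]
\end{theorem}

\begin{proof}
Let $\Sigma$ consist of the places of $L$ above $p$, the infinite places and the places of bad
reduction. Put $\Hglob=\Q_p\otimes\varprojlim_nH^1(L_\Sigma/L_n,T_pA)$, a finitely generated
$\Lambda[1/p]$-module. We suppress the localization map $\Hglob\to\Hloc$ from the notation. Two
facts are needed.
\begin{itemize}
\item We have $\langle z,z'\rangle=0$ for $z,z'\in\Hglob$. This is global reciprocity, since
$H^1(L_{n,w},V)=0$ for $w\nmid p$.
\item For large $n$, the map $\Hglob\to e_nH^1(L_\Sigma/L_n,V)$ is surjective. As in Lemma
\ref{derivative}, this only uses that the second Iwasawa cohomology group is finitely generated.
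\end{itemize}

Let $z_1,\dots,z_k$ generate $\Hglob$, and let $W_n\subset\VV\otimes R$ be spanned by the vectors
$\Col(z_i)(\pi_n)$. For a variable Lagrangian $\ell$, the coordinates of
\[
\Col(z_{i_1})\wedge\cdots\wedge\Col(z_{i_r})\wedge\textstyle\bigwedge^{\mathrm{top}}(\ell\otimes R)
\]
are forms in $\ell$ with coefficients in $\Lambda[1/p]$. Let $r\geq0$ be the largest integer for
which one of these forms is not identically zero on $\LG$. For every $n$ and every Lagrangian
$\ell\subset\VV$, the image of $W_n$ in $(\VV/\ell)\otimes R$ has dimension at most $r$. By the
Genericity Proposition, it has dimension exactly $r$ when $\ell=\ell_n$ and $n$ is large. So Lemma
\ref{tangent} applies to $W_n$ and $\ell_n$.

Choose $x\in\Hglob$ such that $e_nx_n$ is the Kummer class of $P$. Embed $E_n$ in $\C_p$ by
$X\mapsto\pi_n$, and put
\[
w=M^*(\pi_n)\,\partial x,\qquad w'=M^*(\pi_n)\,(\partial x)^\iota .
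\]
Both lie in $\ell_n\otimes R$ by Lemma \ref{adjoint}. The same lemma gives
$\Col(x)=pX\,M^*\LL(x)/t$, so $w\in W_n$. For $z\in\Hglob$, Theorem \ref{regulator} gives
$\{M\Col(z),\LL(x)^\iota\}=0$. Dividing by $t^\iota=-t$ and evaluating at $\pi_n$, we obtain
\[
0=\{M(\pi_n)\Col(z)(\pi_n),(\partial x)^\iota\}=\{\Col(z)(\pi_n),w'\}.
\]
Thus $\{W_n,w'\}=0$.

Let $\lambda$ be the linear form on $\ell_n$ that corresponds to $\omega$ under the isomorphism
of Lemma \ref{adjoint}, and put $u=\omega(\varphi^{-(n+1)}\partial x)\in R\otimes E_n$. Then
$\lambda w=u$ and $\lambda w'=u^\iota$, so $(u,u^\iota)=0$ by Lemma \ref{tangent}. Lemma
\ref{derivative} says that $j_n(u)=c_n\log_\omega P$, and \eqref{isometry} finishes the proof.
\end{proof}

\subsection{Transcendence makes the logarithms span a large space}

The next inequality is Waldschmidt's; see \cite{waldschmidt}, where it is stated over $\Q$. We
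need it at one place of a number field, so we include the proof. It uses Laurent's method of
interpolation determinants.

\begin{proposition}[Waldschmidt]\label{transcendence}
Let $B$ be an abelian variety of dimension $b$ over a number field $K\subset\C_p$, and let
$Y\subset B(K)$ be a free abelian group of rank $k\geq1$. Suppose that $Y\cap B'=0$ for every
abelian subvariety $B'\subsetneq B_{\overline K}$. Then the $\C_p$-span of $\log Y$ in
$\Lie B\otimes\C_p$ has dimension
\[
r\geq\frac{kb}{k+2b}.
\]
\end{proposition}

\begin{proof}
Embed $B$ in a projective space with the origin at $(1:0:\cdots:0)$. Choose coordinates
$z_1,\dots,z_r$ on the span of $\log Y$, scaled so that the functions $(X_i/X_0)\circ\exp$ lie
in $\OO_{\C_p}[[z_1,\dots,z_r]]$. After replacing $Y$ by a subgroup of finite index, every point
of $Y$ is the exponential of a vector with coordinates in $p\OO_{\C_p}$. Fix a basis of $Y$, and
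let $Y(S)$ be the set of its combinations with integer coefficients in $[0,S]$. Below, $T$ is a
large integer and the $c_i$ are positive constants independent of $T$.

We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{philippon}. Let
$\Omega\subset B$ be a finite set containing $0$. If a homogeneous polynomial of degree $T$
vanishes at all sums of $b$ elements of $\Omega$, but not on $B$, then the image of $\Omega$ in
$B/B'$ has at most $c_1T^b$ elements for some abelian subvariety $B'\neq B$. By our hypothesis,
$Y$ injects into every such $B/B'$. Hence, for $S=c_2T^{b/k}$ with $c_2$ large enough, a
polynomial of degree $T$ that vanishes on $Y(S)$ vanishes on $B$.

So we can find $I$ monomials of degree $T$, where $c_3T^b\leq I\leq c_4T^b$, and $I$ points of
$Y(S)$, such that the determinant $\mathcal D$ of the values of the monomials at the points is
non-zero. Here we normalize $X_0=1$. The points have logarithmic height at most $c_5S^2$, so the
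product formula gives
\[
\ord_p\mathcal D\leq c_6\,(I\,TS^2+I\log I)\leq c_7\,I\,TS^2 .
\]
On the other hand, expanding the rows in powers of $z$ writes $\mathcal D$ as a convergent
integral combination of determinants, each formed from $I$ distinct monomials in
$z_1,\dots,z_r$. The degrees of $I$ distinct monomials add up to at least $c_8I^{1+1/r}$, so
$\ord_p\mathcal D\geq c_8I^{1+1/r}$. Letting $T\to\infty$ gives $b/r\leq1+2b/k$.
\end{proof}

\subsection{There is thus no room for new points: Main Theorem}

Let $K/\Q$ be a finite Galois extension with group $G$, and let $\rho$ be an absolutely
irreducible representation of $G$ on a $\Q$-vector space of dimension $d$. Fix a non-zero vector
$v_0\in\rho$, and put
\[
K_\rho=\{\psi(v_0):\psi\in\Hom_G(\rho,K)\}\subset K .
\]
By the normal basis theorem, $K_\rho$ has dimension $d$. The trace form of $K$ is non-degenerate
on it: $K_\rho\otimes\C$ is the space of matrix coefficients $\tau\mapsto\lambda(\tau v_0)$ on
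$G$, which is spanned by real-valued functions, and the trace form becomes
$\sum_\tau f(\tau)f'(\tau)$. Let $\det K_\rho\in\Q^\times/\Q^{\times2}$ be its determinant.

\begin{theorem}\label{artin}
Let $A/\Q$ be generic at $p$ and of dimension $g$, and suppose that the ramification index of
$p$ in $K$ divides $p-1$. Suppose that
\begin{enumerate}
\item[(a)] $d$ is odd and $g>d(d-1)$, or
\item[(b)] $d$ is even, $(-1)^{d/2}\det K_\rho$ is a non-residue, and $2g>d(d-2)$.
\end{enumerate}
Then $\rho\otimes\chi$ occurs in $A(K_\infty)\otimes\C$ for only finitely many finite order
characters $\chi$ of $\Gamma$.
\end{theorem}

\begin{proof}
By Abhyankar's lemma, $L=K(\mu_p)$ is a field as in Section \ref{matrix}. We have
$\Gal(K_n/\Q)=G\times\Gamma_n$. Let $n$ be large enough for the Isotropy Theorem, and suppose
that $\rho\otimes\chi$ occurs for some $\chi$ of order $p^n$. Put $Z=\Q[\Gamma_n]/(\Phi_n)$. Let
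$Z^+$ be its maximal real subfield, and put $N=[Z^+:\Q]$. Then $Z\otimes\Q_p=E_n$ and
$Z^+\otimes\Q_p=E_n^+$. By assumption, $A(K_n)\otimes\Q$ contains a copy $Y$ of the simple
module $\rho\otimes Z$, of dimension $2dN$. All points of $Y$ are new. Put
\[
\XX=\Hom_{G\times\Gamma_n}(Y,K_n\otimes\Q_p),
\]
an $E_n$-vector space of dimension $d$. Each $\log_\omega$ restricts to an element of $\XX$. Let
$U\subset\XX$ be the $E_n^+$-span of these elements. We bound its dimension from both sides.

\emph{The upper bound.} Evaluation at the point $P=v_0\otimes1$ identifies $\XX$ with
$K_\rho\otimes e_n(\Q_n\otimes\Q_p)\subset N_n$. On this space, $h$ is the tensor product of the
trace form of $K_\rho$ with a non-degenerate Hermitian form of rank one. Write $(\XX,h)$ as the
orthogonal sum of hyperbolic planes and an anisotropic space of dimension $a$, so that
$a\equiv d\pmod 2$. In case (a), we have $a\geq1$.

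In case (b), we claim that $a\geq2$. Otherwise $h$ is hyperbolic, and then
$(-1)^{d/2}\det K_\rho$ is a norm from $E_n$ to $E_n^+$. Write this number as $p^iu$ with $u$ a
$p$-adic unit. Taking norms down to $\Q_p$, we see that $(p^iu)^N$ lies in the norm group
$p^\Z(1+p^n\Z_p)$ of $E_n$. Since $N=p^{n-1}(p-1)/2$, this makes $u$ a square modulo $p$, contrary
to our hypothesis.

Now $Q(x)=h(x,x)$ is a quadratic form over $E_n^+$ in $2d$ variables. It is the sum of a split
form and an anisotropic form in $2a$ variables, so its Witt index is $d-a$. By the Isotropy
Theorem, $Q(\log_\omega)=0$ for all $\omega$. Since $\log_\omega$ is linear in $\omega$, these
vectors are also pairwise orthogonal for $Q$. So $U$ is totally isotropic, and
\begin{equation}\label{upper}
\dim_{\Q_p}U\leq N(d-a).
\end{equation}

\emph{The lower bound.} Choose $\alpha_1,\dots,\alpha_N\in\Z[\Gamma_n]$ that map to a basis of
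$Z^+$, and a free abelian group $Y_0\subset A(K_n)$ with $Y_0\otimes\Q=Y$. Embed $Y_0$ in
$B=A^N$ by $y\mapsto(\alpha_1y,\dots,\alpha_Ny)$. Since $\End(A_{\overline\Q})=\Z$, every proper
abelian subvariety $B'$ of $B$ is killed by a non-zero homomorphism $(k_i):A^N\to A$ with
$k_i\in\Z$. The element $\sum k_i\alpha_i$ is non-zero in the field $Z^+$, so it is injective on
$Y$. Hence $Y_0\cap B'=0$, and Proposition \ref{transcendence} applies with $k=2dN$ and $b=gN$.

Fix an embedding $K_n\subset\C_p$. It induces an isomorphism
$\XX\otimes_{\Q_p}\C_p\cong\Hom_\Q(Y,\C_p)$, because $K_n\otimes\C_p$ is the space of all
functions on $G\times\Gamma_n$. This isomorphism carries $U\otimes\C_p$ to the span of the
functionals $y\mapsto\log_\omega(\alpha_iy)$. These are the coordinates of the logarithm of $y$ in
$B$. Since row rank equals column rank, $\dim_{\Q_p}U$ is the number $r$ of Proposition
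\ref{transcendence}. Thus
\begin{equation}\label{lower}
\dim_{\Q_p}U\geq\frac{2dN\cdot gN}{2dN+2gN}=N\,\frac{dg}{d+g}.
\end{equation}

Together, \eqref{upper} and \eqref{lower} give $ag\leq d(d-a)$. This contradicts (a) when
$a\geq1$, and (b) when $a\geq2$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
Let $K$ be the Galois closure of $F$. It is tamely ramified at $p$, and its ramification index is
the least common multiple of those of $F$, so it divides $p-1$. By double transitivity, the
permutation representation attached to $F$ is $1\oplus\rho$, with $\rho$ absolutely irreducible of
dimension $d=m-1$ over $\Q$. Take $v_0$ fixed by $\Gal(K/F)$. Then $K_\rho$ is the space of
elements of $F$ of trace zero. If $d$ is even, it follows that $\det K_\rho=m\disc(F)$ modulo
squares.

Theorem \ref{artin} now applies to $\rho$ and to the trivial representation. So the rank of
$A(F_n)$ is constant from some level $n_0$ on. The torsion subgroup of $A(F_\infty)$ is finite by
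Imai's theorem \cite{imai}, say of order $s$. For $P\in A(F_\infty)$ and
$\tau\in\Gal(F_\infty/F_{n_0})$, the point $\tau P-P$ is torsion. Hence
$sA(F_\infty)\subset A(F_{n_0})$, and $A(F_\infty)$ is finitely generated.
\end{proof}

\section{Proof of the Genericity Proposition}\label{proofgen}

For elliptic curves, Sprung \cite[\S4.1]{sprung13} evaluates $\Lambda$-linear combinations of the
entries of a product like $C_n\cdots C_1$ at $\pi_n$, by finding a single term of least valuation.
We do the same for forms of any degree. To find the term, we first replace the growing product by
one fixed matrix, using Fontaine's theory of $\varphi$-modules \cite{fontaine}.

\subsection{Telescoping the product}

Let $\C_p^\flat$ be the tilt of $\C_p$, and let $\varepsilon=(\zeta_{p^n})_n\in\C_p^\flat$. Let
$\mathbf E$ be the algebraic closure of $\F_p((\varepsilon-1))$ in $\C_p^\flat$, with valuation
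ring $\mathbf E^+$. We embed $\Lambda$ in the ring of Witt vectors $\mathbb W(\mathbf E^+)$ by
$1+X\mapsto[\varepsilon]$. The Frobenius $\varphi$ of this ring satisfies $\varphi(X)=\Phi_1X$ and
$\varphi(C_n)=C_{n+1}$. Let $\theta:\mathbb W(\OO_{\C_p^\flat})\to\OO_{\C_p}$ be Fontaine's map,
and put $\theta_n=\theta\circ\varphi^{-n}$. On $\Lambda$, the map $\theta_n$ is evaluation at
$\pi_n$. We write $\breve\Q_p=\mathbb W(\overline\F_p)[1/p]\subset\C_p$.

\begin{lemma}\label{telescope}
There is a matrix $\Pi$ with entries in $\mathbb W(\mathbf E^+)$, invertible over
$\mathbb W(\mathbf E)$, such that
\[
\varphi(\Pi)=C_1\Pi\qquad\text{and}\qquad\Pi^{\mathrm T}J\,\Pi=XJ .
\]
The subspace $y=\theta_1(\Pi)^{-1}\ell_1$ is Lagrangian, and $\ell_n=\theta_n(\Pi)\,y$ for all
$n\geq1$.
\end{lemma}

\begin{proof}
The matrix $C_1$ is invertible over $\mathbb W(\mathbf E)$, and $\mathbf E$ is algebraically
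closed. So the first equation has a solution $\Pi\in\GL_{2g}(\mathbb W(\mathbf E))$. For
$x=\sum p^i[x_i]$, put $|x|_k=\max_{i<k}|x_i|$. This is ultrametric and submultiplicative, and
$|\varphi x|_k=|x|_k^p$. Taking maxima over the entries, we get $|\Pi|_k^p\leq|\Pi|_k$ for all
$k$. So the entries of $\Pi$ lie in $\mathbb W(\mathbf E^+)$.

Since $C_1$ has multiplier $\Phi_1$, the invertible alternating matrix
$X^{-1}\Pi^{\mathrm T}J\Pi$ is fixed by $\varphi$. It therefore lies in $\GL_{2g}(\Z_p)$. We can
make it equal to $J$ by multiplying $\Pi$ on the right by an element of $\GL_{2g}(\Z_p)$. In
particular, $\theta_n(\Pi)\in\GSp_{2g}(\C_p)$ for $n\geq1$.

Applying $\theta_n$ to $\varphi^n(\Pi)=C_n\cdots C_1\Pi$ gives
\begin{equation}\label{telescoped}
\theta(\Pi)=(C_n\cdots C_1)(\pi_n)\,\theta_n(\Pi).
\end{equation}
So $\theta_n(\Pi)^{-1}\ell_n$ is the kernel of $\theta(\Pi)$, whatever $n$ is.
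\end{proof}

The point $y$ is the Hodge--Tate filtration of $A$ in disguise. The next lemma is where we use the
Zariski density of the local Galois image.

\begin{lemma}\label{transcendental}
A form with coefficients in $\breve\Q_p$ that vanishes at $y$ vanishes identically on $\LG$.
\end{lemma}

\begin{proof}
The group $H=\Gal(\overline\Q_p/\Q_p(\mu_{p^\infty}))$ acts on $\mathbb W(\mathbf E)$, fixes
$\Lambda$, and commutes with $\varphi$ and $\theta$. For $\tau\in H$, the matrix
$\kappa(\tau)=\Pi^{-1}\tau(\Pi)$ is fixed by $\varphi$. We obtain a representation
$\kappa:H\to\Sp_{2g}(\Z_p)$, and $\tau(y)=\kappa(\tau)^{-1}y$.

We claim that $\kappa\otimes\Q_p\cong V|_H$. The embedding of $\Lambda$ extends to
$\HH\to B_{\mathrm{cris}}^+$, compatibly with $\varphi$ and $\theta$, and $H$ fixes the image. The
definition of $M$ shows that $M=C_\varphi\,\varphi(M)\,C_1$ and $M(0)=C_\varphi$. Put
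$\Xi=C_\varphi^{-1}M\Pi$. Then $C_\varphi\,\varphi(\Xi)=\Xi$, so the columns of $\Xi$ are
$\varphi$-invariant vectors of $D\otimes B_{\mathrm{cris}}^+$. Also $\theta(\Xi)=\theta(\Pi)$,
whose columns lie in $\Fil^0\otimes\C_p$ by \eqref{telescoped}. As $\Fil^{-1}D=D$, the columns of
$\Xi$ lie in
\[
\Fil^0(D\otimes B_{\mathrm{cris}})^{\varphi=1}=V .
\]
They form a basis because $\det\Xi\neq0$, and $\tau(\Xi)=\Xi\,\kappa(\tau)$. This proves the claim.

Let $H_0\subset H$ be the subgroup fixing $\breve\Q_p$. It contains all commutators of
$\Gal(\overline\Q_p/\Q_p)$, so its image is Zariski dense in $\Sp(V)$. By the claim and a
comparison of dimensions, $\kappa(H_0)$ is Zariski dense in $\Sp_{2g}$. Hence the orbit $H_0y$ is
Zariski dense in $\LG$. A form over $\breve\Q_p$ that vanishes at $y$ vanishes on this orbit.
\end{proof}

\subsection{Finding the dominant term}

\begin{lemma}\label{dominant}
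Let $y_1,\dots,y_r\in\C_p$ be linearly independent over $\breve\Q_p$, and let
$f_1,\dots,f_r\in\mathbb W(\mathbf E^+)[1/p]$ be not all zero. Then
$\sum_i\theta_n(f_i)\,y_i\neq0$ for all large $n$.
\end{lemma}

\begin{proof}
After scaling, the $y_i$ are integral, and the $f_i$ are integral and not all divisible by $p$.
All norms on $\breve\Q_p^{\,r}$ are equivalent. So there is an integer $\nu$ such that
\begin{equation}\label{bounded}
\ord_p\Big(\sum_ia_iy_i\Big)<\nu\qquad\text{whenever the }a_i\in\mathbb W(\overline\F_p)
\text{ are not all divisible by }p .
\end{equation}
Write $f_i\equiv\sum_{s<\nu}p^s[x_{is}]\pmod{p^\nu}$. The $p^\nu$-th roots of the finitely many
$x_{is}$ lie in the valuation ring $k[[u]]$ of a finite extension of $\F_p((\varepsilon-1))$.
Here $k$ is a finite field. If $\tilde z$ is any lift of $z\in k[[u]]$, then
$[z^{p^\nu}]\equiv\tilde z^{\,p^\nu}\pmod{p^\nu}$. Taking for $\tilde z$ a power series in $[u]$,
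we find that
\[
f_i\equiv\sum_{j\geq0}a_{ij}[u]^j\pmod{p^\nu},
\]
with $a_{ij}\in\mathbb W(k)$ not all divisible by $p$. Put $u_n=\theta_n([u])$. Its valuation is
positive and proportional to $p^{-n}$. We have
\[
\sum_i\theta_n(f_i)y_i\equiv\sum_{j\geq0}b_{j,n}\,u_n^j\pmod{p^\nu},
\qquad\text{where } b_{j,n}=\sum_i\varphi^{-n}(a_{ij})\,y_i .
\]
The $b_{j,n}$ depend only on $n$ modulo $[k:\F_p]$, so we fix this residue class. They take
finitely many values modulo $p^\nu$. By \eqref{bounded}, their valuations therefore have a minimum
$\mu<\nu$. Let $\lambda$ be the first index $j$ at which it is attained. For large $n$, the term
$b_{\lambda,n}u_n^\lambda$ has smaller valuation than every other term, and
$\mu+\lambda\ord_p(u_n)<\nu$. So the sum has valuation $\mu+\lambda\ord_p(u_n)$ and is not zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{genericity}]
Let $m_1,\dots,m_r$ be a $\Q_p$-basis of the forms of degree $\deg\Psi$, modulo those that vanish
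on $\LG$. The matrix $\Pi$ is a symplectic similitude, so it induces an automorphism of $\LG$ over
$\mathbb W(\mathbf E)[1/p]$. On $\LG$, we can thus write
\[
\Psi(X;\Pi\,\ell)=\sum_if_i\,m_i(\ell),
\]
with $f_i\in\mathbb W(\mathbf E^+)[1/p]$ not all zero. Fix Pl\"ucker coordinates for $y$. The
numbers $m_i(y)$ are linearly independent over $\breve\Q_p$ by Lemma \ref{transcendental}. By Lemma
\ref{telescope}, we have $\Psi(\pi_n;\ell_n)=\sum_i\theta_n(f_i)\,m_i(y)$. Now apply Lemma
\ref{dominant}.
\end{proof}

\section{Generic Hyperelliptic Jacobians}\label{examples}

Let $q\equiv3\pmod4$ be a prime, different from $p$, such that the order $e$ of $p$ modulo $q$ is
even and at least $24$. There are infinitely many such $q$: it suffices that $q>p^{24}$ and that
$p$ is not a square modulo $q$. Put $g=(q-1)/2$, which is odd. Let $\mathcal U\cong(p\Z_p)^q$ be
the set of monic $f\in\Z_p[x]$ of degree $q$ with $f\equiv x^q+1\pmod p$. For $f\in\mathcal U$, the
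curve $y^2=f(x)$ has genus $g$ and good reduction. Let $V_f$ be the rational Tate module of its
Jacobian.

\begin{proposition}\label{existence}
For all $f$ in a dense open subset of $\mathcal U$, the image of $\Gal(\overline\Q_p/\Q_p)$ is
Zariski dense in $\GSp(V_f)$.
\end{proposition}

\begin{proof}
We vary the Hodge filtration against a fixed Frobenius, as Lawrence and Venkatesh do in \cite{lv}.
The $\varphi$-module $D=D_{\mathrm{cris}}(V_f)$ depends only on the special fibre
$y^2=x^q+1$, while $\Fil^0$ defines an analytic map $\mathcal U\to\LG(\Q_p)$. The topological
monodromy of the hyperelliptic family is Zariski dense in $\Sp_{2g}$ \cite{acampo}. By
\cite[\S3.4, Lemma 3.3]{lv}, the preimage of a proper closed subvariety of $\LG$ therefore lies in
the zero set of a non-zero analytic function on $\mathcal U$. So it suffices to show that the
filtrations of the exceptional $f$ lie in a subvariety of dimension less than
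$\dim\LG=g(g+1)/2$. We extend coefficients to $\overline\Q_p$.

The special fibre is dominated by the Fermat curve of degree $p^{e/2}+1$, so it is supersingular.
Its cohomology is a sum of $2g$ distinct eigenlines for $\mu_q$, which Frobenius permutes in
cycles of length $e$. So $\varphi$ is semisimple, all its slopes are $-1/2$, and each eigenvalue
has multiplicity at most $2g/e$.

\emph{Suppose that $V_f$ is reducible.} Taking an orthogonal complement if necessary, we find a
non-zero subrepresentation of dimension at most $g$. By weak admissibility, it corresponds to a
$\varphi$-stable subspace $D'$ of dimension $2a\leq g$ with $\dim(D'\cap\Fil^0)=a$. The possible
$D'$ form a family of dimension at most $2a\cdot2g/e$, and the $a$-planes in $D'$ form one of
dimension $a^2$. The Lagrangians through a given isotropic $a$-plane have codimension
$ag-a(a-1)/2$ in $\LG$. So the filtrations in question have codimension at least
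\[
a\Big(g-\frac{a-1}2-a-\frac{4g}e\Big)>a\Big(\frac g4-\frac g6\Big)>0 .
\]

\emph{Suppose that $V_f$ is irreducible, but reducible on an open subgroup.} The component group of
the Zariski closure of the image is cyclic and unramified, since crystalline representations with
finite image are unramified. By Clifford theory, $V_f\cong V_f\otimes\eta$ for an unramified
character $\eta$ of prime order $k$. So there is an $s\in\GL(D)$ that preserves $\Fil^0$ and
satisfies $\varphi s=\xi s\varphi$, where $\xi$ is a primitive $k$-th root of unity. The adjoint
$s^*$ has the same two properties. By Schur's lemma, $s^*=\pm s$, and we can scale $s$ so that
$s^k=1$. The $k$ eigenspaces of $s$ are permuted by $\varphi$, so each has dimension $2g/k$.

The possible $s$ form a family of dimension at most $2g\cdot2g/e\leq g^2/6$. If $k\geq3$, the
$s$-stable subspaces form a family of dimension at most $k(g/k)^2\leq g^2/3$. If $k=2$, then
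$s^*=s$ is impossible, since the eigenspaces would be symplectic of odd dimension $g$. So
$s^*=-s$ and both eigenspaces are Lagrangian. An $s$-stable Lagrangian is then determined by its
intersection with one of them, which gives dimension at most $g^2/4$. In all cases the filtrations
in question form a family of dimension at most $g^2/2<\dim\LG$.

\emph{Suppose that $V_f$ is irreducible on every open subgroup.} Let $\mathbf G$ be the identity
component of the Zariski closure of the image of inertia. It contains the derived group of the
identity component for the full image, so it acts absolutely irreducibly. By Sen's theorem
\cite{sen}, $\mathbf G$ is the smallest $\Q_p$-subgroup through which the Hodge--Tate cocharacter
factors, and this cocharacter has weights $0$ and $1$. By \cite[Proposition 4.7]{pink}, an
absolutely irreducible group of symplectic similitudes generated in this way equals $\GSp_{2g}$,
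unless $2g$ is a $k$-th power or equals $\binom{2k}{k}$ for some odd $k>1$. Neither happens, because
$2g\equiv2\pmod4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Take $q$ as above with $g>m_0^2$. The open set in Proposition \ref{existence} contains a full
congruence class modulo some power of $p$, hence a positive proportion of the monic $f\in\Z[x]$ of
degree $q$. For these $f$, the Jacobian is generic at $p$, and the Main Theorem applies to every
$F$ in the statement. The group $\mathrm{Jac}(\mathcal C)(F_\infty)$ is then defined over some
$F_n$. Embedding $\mathcal C$ in its Jacobian by the point at infinity, we get
$\mathcal C(F_\infty)=\mathcal C(F_n)$. This is finite by Faltings' theorem \cite{faltings}.
\end{proof}

\section{Relation to the work of Lei and Ponsinet}

Lei and Ponsinet \cite{lp} work with the same logarithmic matrix, for supersingular abelian
varieties over number fields unramified at $p$. They assume that signed Selmer groups are
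cotorsion, and give an explicit sufficient condition for the rank to be bounded. In the notation of
Theorem \ref{isotropy}, the aim is to show that $W_n\cap(\ell_n\otimes R)=0$. Cotorsion says that
certain minors of the matrix of the $\Col(z_i)$ are non-zero, and their condition prevents
cancellation when these minors are combined with the entries of $(C_n\cdots C_1)(\pi_n)$.

For $A$ generic at $p$, the Genericity Proposition rules out every accidental cancellation. What
it cannot rule out is that $W_n$ meets $\ell\otimes R$ for \emph{all} Lagrangians $\ell$. This
would happen, for instance, if $W_n$ contained $\VV\otimes R'$ for a non-zero subspace $R'$, and
global duality does not forbid it. The Isotropy Theorem holds whether or not this happens. That is
why we need no hypothesis on Selmer groups, and also why our conclusion concerns points only.

The same example shows where the method stops. If the Hermitian space $\XX$ is hyperbolic, the
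Isotropy Theorem only gives $\dim_{\Q_p}U\leq Nd$. The lower bound \eqref{lower} tends to $Nd$ as
$g$ grows, but never reaches it.

\end{document}
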